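\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage]{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Bim}{\operatorname{Bim}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Projective pluricanonical representations]{Finiteness of projective pluricanonical representations via invariant measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Loginov and Shramov proved that the group of bimeromorphic self-maps of a compact complex manifold $X$ with $\kappa(X)=\dim X-1$ has finite image under the projective pluricanonical representation. We give a short proof of this theorem which uses neither the canonical bundle formula nor the theory of elliptic fibrations. The proof needs no assumption on the Kodaira dimension, so it also answers their question about arbitrary compact complex manifolds.
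\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This note concerns the action of bimeromorphic self-maps on pluricanonical forms. For a compact complex manifold $X$ and a positive integer $m$, the group $\Bim(X)$ of such maps acts on the space $\mathcal V=\mathrm H^0(X,mK_X)$. This gives the \emph{pluricanonical representation} and the \emph{projective pluricanonical representation}
\[
\rho_m\colon \Bim(X)\to\GL(\mathcal V),
\qquad
\overline\rho_m\colon \Bim(X)\to\PGL(\mathcal V).
\]
The basic result about them goes back to Deligne, Nakamura and Ueno.

\begin{theorem}[{\cite[Theorem 14.10]{Ue75}, see also \cite{NU73}}]
\label{thm-Ueno}
If $X$ is a Moishezon manifold, then $\rho_m$ has finite image.
\end{theorem}

This fails for some non-algebraic tori, see \cite[Remark 14.6]{Ue75}. For an arbitrary $X$, Loginov \cite[Theorem 1.4]{Lo25} bounded the orders of finite subgroups in the images of both representations. For surfaces of Kodaira dimension $1$, finiteness of the image of $\overline\rho_m$ is due to Prokhorov and Shramov \cite[Proposition 1.2]{PSh20}; see also \cite[\S3]{Da26} for pairs on K\"ahler surfaces. Loginov and Shramov extended the result of \cite{PSh20} to all dimensions.

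\begin{theorem}[{\cite[Theorem 1.4]{LS25}}]
\label{thm-LS}
Let $X$ be a compact complex manifold with $\kappa(X)=\dim X-1$. Then $\overline\rho_m$ has finite image for $m$ sufficiently large and divisible.
\end{theorem}

Their proof goes through an analytic canonical bundle formula for elliptic fibrations, Kodaira's list of singular fibers, and finiteness of automorphism groups of log canonical pairs of general type. It also relies on Theorem~\ref{thm-Ueno}. They ask in \cite[Question 1.3]{LS25} whether the image of $\overline\rho_m$ can be infinite for some compact complex manifold. We give a direct proof of Theorem~\ref{thm-LS}, and the same argument shows that the answer is no.

\begin{theorem}
\label{main-theorem}
For every compact complex manifold $X$ and every positive integer $m$, the group $\overline\rho_m(\Bim(X))$ is finite.
\end{theorem}

None of the results quoted above is used. Apart from textbook facts, we need only resolution of singularities.

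\subsection*{Sketch of proof}
A non-zero form $s\in\mathcal V$ defines a finite measure $|s|^{2/m}$ on~$X$. Given another form $t\in\mathcal V$, push this measure forward to $\CC$ by the function~$t/s$. The result does not change if we move the pair $(s,t)$ by an element of the closure of $\rho_m(\Bim(X))$, which is a compact Lie group. If the image of $\overline\rho_m$ is infinite, we choose $s$ and $t$ to be eigenvectors of a non-scalar one-parameter subgroup, and obtain a non-zero finite measure on $\CC$ invariant under rotations.

On the other hand, the density of this measure is locally a Hermitian expression in finitely many periods, and periods are holomorphic. Together with rotation invariance, this forces the density, viewed as a function of $\log|z|^2$, to solve a linear differential equation with constant coefficients on the whole real line. Such an equation has no non-zero integrable solutions.

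\medskip
Several ingredients are borrowed. The invariant $\int_X|s|^{2/m}$ and the cyclic cover of Lemma~\ref{lem-cover} come from the proof of Theorem~\ref{thm-Ueno}, see \cite[\S14]{Ue75}. Push-forward measures of the above kind appear in Rudin's equimeasurability theorem \cite{Ru76}, which was applied to pluricanonical forms in \cite{Ma03} and \cite{In19}, among other works. Lemma~\ref{lem-periods} is the classical expression of a fiber integral through periods, cf.~\cite{Ba82}. Lemma~\ref{lem-ODE} is a variant of Levi-Civita's theorem on addition formulas \cite{LC13}. The plan of excluding a one-parameter group is also followed, for algebraic groups, in \cite[Proposition 3.4]{LS25}. The step that appears to be new is Proposition~\ref{prop-not-invariant}, which takes the place of the canonical bundle formula.

\section{Preliminaries}

\subsection{Complex manifolds}
Complex manifolds are connected, except in Lemma~\ref{lem-periods}. The letter $n$ stands for the dimension of $X$, which we assume to be positive. A map $g\in\Bim(X)$ is holomorphic outside an analytic subset of codimension at least $2$, so by the Hartogs theorem it acts on $\mathcal V$ by pull-back. We set $\rho_m(g)=(g^{-1})^*$.

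We use Hironaka's theorem in the following form, see \cite[\S2]{Ue75} or \cite{BM97}. If $f$ is a meromorphic function on an irreducible reduced compact complex space $Z$, then there are a compact complex manifold $W$ and a bimeromorphic holomorphic map $W\to Z$ such that the pull-back of $f$ is a holomorphic map $W\to\PP^1$. Indeed, it suffices to resolve the singularities of the graph of $f$.

\subsection{Measures}
Let $s\in\mathrm H^0(X,mK_X)$ be non-zero. In local coordinates, write $s=u\,(dz)^{\otimes m}$, where $dz=dz_1\wedge\ldots\wedge dz_n$. The formula
\[
\mu_s=|u|^{2/m}\; i^{n^2}dz\wedge d\bar z
\]
defines a continuous non-negative form of top degree on $X$, which we regard as a measure. Its total mass is finite and positive, and proper analytic subsets have measure zero. Thus for a meromorphic function $f$ on $X$ the push-forward $f_*\mu_s$ is a finite Borel measure on $\CC$ of the same mass. Note that
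\[
\mu_{cs}=|c|^{2/m}\mu_s \quad (c\in\CC^\times),
\qquad
\mu_{\omega^{\otimes m}}=\mu_\omega=i^{n^2}\omega\wedge\overline\omega
\]
for a holomorphic $n$-form $\omega$.

Let $\pi\colon W\dashrightarrow X$ be either a surjective holomorphic map or a bimeromorphic map between compact complex manifolds of dimension $n$. After removing proper analytic subsets, $\pi$ becomes an unramified covering of finite degree. Hence the change of variables formula gives
\begin{equation}
\label{eq-change}
(\pi^*f)_*\,\mu_{\pi^*s}=\deg\pi\cdot f_*\mu_s.
\end{equation}

\section{Preparations}

We need three lemmas. The first one reduces pluricanonical forms to canonical ones.

\begin{lemma}[{cf. \cite[\S14]{Ue75}}]
\label{lem-cover}
Let $X$ be a compact complex manifold, let $s\in\mathrm H^0(X,mK_X)$ be non-zero, and let $f$ be a meromorphic function on $X$. Then there exist a compact complex manifold $W$ of dimension $n$, a surjective holomorphic map $\pi\colon W\to X$, and a holomorphic $n$-form $\omega$ on $W$, such that $\pi^*s=\omega^{\otimes m}$ and $\pi^*f$ is a holomorphic map $W\to\PP^1$.
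\end{lemma}

\begin{proof}
Let $p\colon L\to X$ be the total space of $K_X$. Local coordinates $z$ on $X$ give coordinates $(z,y)$ on $L$, and the tautological $n$-form $y\,dz$ is globally defined on $L$. Put
\[
Z=\{v\in L\mid v^{\otimes m}=s(p(v))\}.
\]
If $s=u\,(dz)^{\otimes m}$, then $Z$ has the local equation $y^m=u(z)$. So $Z$ is a compact hypersurface which is finite over $X$, and each of its irreducible components maps onto $X$. Obtain $W$ by applying Hironaka's theorem to one of the components and to the function $p^*f$. Let $\omega$ be the pull-back of $y\,dz$ to $W$. The equation $y^m=u$ gives $\omega^{\otimes m}=\pi^*s$.
\end{proof}

The second lemma describes the push-forward of $\mu_\omega$ near a regular value.

\begin{lemma}
\label{lem-periods}
Let $D\subset\CC$ be an open disc with coordinate $w$. Let $q\colon M\to D$ be a proper holomorphic submersion from a possibly disconnected complex manifold of dimension $n$, and let $\omega$ be a holomorphic $n$-form on $M$. Then there are holomorphic functions $a_1,b_1,\ldots,a_N,b_N$ on $D$ such that
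\[
q_*\big(i^{n^2}\omega\wedge\overline\omega\big)=\Big(\sum_{j=1}^N a_j\overline{b_j}\Big)\, i\,dw\wedge d\bar w.
\]
\end{lemma}

\begin{proof}
Using a partition of unity, write $\omega=dq\wedge\eta$ for a $C^\infty$ form $\eta$ of type $(n-1,0)$. If $\omega=u\,dq\wedge dz_2\wedge\ldots\wedge dz_n$ in local coordinates $(q,z_2,\ldots,z_n)$, then $\eta$ restricts to $u\,dz_2\wedge\ldots\wedge dz_n$ on each fiber $F_w=q^{-1}(w)$. This restriction is a holomorphic form of top degree, so it is closed. By Fubini's theorem, the density we are looking for is
\[
h(w)=i^{(n-1)^2}\int_{F_w}\eta\wedge\overline\eta.
\]

Fix a fiber $F$. By Ehresmann's theorem, there is a $C^\infty$ map $r\colon M\to F$ which restricts to an orientation preserving diffeomorphism on every fiber. Choose closed real forms $\alpha_1,\ldots,\alpha_N$ on $F$ representing a basis of $\mathrm H^{n-1}(F,\RR)$, and consider the smooth functions
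\[
a_j(w)=\int_{F_w}\eta\wedge r^*\alpha_j.
\]
The form $\omega\wedge r^*\alpha_j$ is closed. So for every closed disc $B\subset D$ the theorems of Fubini and Stokes give
\[
\int_{\partial B}a_j\,dw=\int_{q^{-1}(\partial B)}\omega\wedge r^*\alpha_j=0.
\]
By Morera's theorem, $a_j$ is holomorphic.

Since $F$ is compact of real dimension $2(n-1)$, Poincar\'e duality provides a basis $\beta_1,\ldots,\beta_N$ of $\mathrm H^{n-1}(F,\RR)$ with $\int_F\beta_j\wedge\alpha_k=\delta_{jk}$. The class of $\eta|_{F_w}$ then equals $\sum_j a_j(w)\,(r|_{F_w})^*\beta_j$. Therefore
\[
h=\sum_{j,k}c_{jk}\,a_j\overline{a_k},
\qquad\text{where}\quad
c_{jk}=i^{(n-1)^2}\int_F\beta_j\wedge\beta_k.
\]
It remains to put $b_j=\sum_k\overline{c_{jk}}\,a_k$.
\end{proof}

The third lemma is about functions of one variable.

\begin{lemma}
\label{lem-ODE}
Let $H\colon\RR\to\RR$ be real analytic and integrable. Suppose that on some open disc $D\subset\CC$ one has
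\[
H(w+\bar w)=\sum_{j=1}^N a_j(w)\overline{b_j(w)}
\]
with $a_j$ and $b_j$ holomorphic. Then $H=0$.
\end{lemma}

\begin{proof}
Pick $w_0\in D$ and put $x_0=w_0+\bar w_0$. Applying $\partial_w^k\partial_{\bar w}^l$ to both sides, we get
\begin{equation}
\label{eq-derivatives}
H^{(k+l)}(x_0)=\sum_{j=1}^N a_j^{(k)}(w_0)\,\overline{b_j^{(l)}(w_0)}
\qquad\text{for all } k,l\geqslant0.
\end{equation}
Any $N+1$ vectors in $\CC^N$ are linearly dependent. So there are $c_0,\ldots,c_N\in\CC$, not all zero, with $\sum_k c_k a_j^{(k)}(w_0)=0$ for every $j$. By \eqref{eq-derivatives}, the real analytic function $\sum_k c_kH^{(k)}$ vanishes at $x_0$ together with all its derivatives. Hence
\[
\sum_{k=0}^N c_kH^{(k)}=0\quad\text{on }\RR.
\]
Taking the Fourier transform of tempered distributions, we obtain
\[
\Big(\sum_{k=0}^N c_k(i\xi)^k\Big)\widehat H(\xi)=0.
\]
The first factor is a non-zero polynomial, and $\widehat H$ is continuous because $H$ is integrable. Thus $\widehat H=0$, and so $H=0$.
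\end{proof}

\section{Invariant measures}

We first combine the three lemmas into a statement that does not involve $\Bim(X)$.

\begin{proposition}
\label{prop-not-invariant}
Let $X$ be a compact complex manifold, let $s\in\mathrm H^0(X,mK_X)$ be non-zero, and let $f$ be a non-constant meromorphic function on $X$. Then the measure $f_*\mu_s$ is not invariant under the group of rotations $z\mapsto e^{i\theta}z$, $\theta\in\RR$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem-cover} and formula \eqref{eq-change}, we may assume that $s$ is a holomorphic $n$-form and that $f\colon X\to\PP^1$ is holomorphic. The critical locus of $f$ is a compact analytic set, and $f$ is constant on each of its finitely many irreducible components. So the set $U\subset\CC^\times$ of regular values has finite complement in $\PP^1$, and $f^{-1}(U)$ has full measure in $X$.

For a small disc $D\subset\CC$ with $\exp(D)\subset U$, apply Lemma~\ref{lem-periods} to the map $q=\log f\colon f^{-1}(\exp(D))\to D$. We see that on $U$ one has
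\[
f_*\mu_s=h(z)\,\frac{i\,dz\wedge d\bar z}{|z|^2},
\]
where the function $h\geqslant0$ satisfies
\begin{equation}
\label{eq-density}
h(e^w)=\sum_{j=1}^N a_j(w)\overline{b_j(w)}
\end{equation}
on each such disc, for some holomorphic functions $a_j$ and $b_j$. In particular, $h$ is real analytic on $U$.

Suppose that $f_*\mu_s$ is invariant under rotations. Since $h$ is continuous, it follows that $h(z)=h(z')$ whenever $z,z'\in U$ and $|z|=|z'|$. Every circle centered at $0$ meets $U$. Hence there is a function $H\geqslant0$, defined on all of $\RR$, such that
\[
h(e^w)=H(w+\bar w)\qquad\text{whenever } e^w\in U.
\]
It is real analytic at every point $x_0\in\RR$: choosing $w_0$ with $w_0+\bar w_0=x_0$ and $e^{w_0}\in U$, we have $H(x_0+x)=h(e^{w_0+x/2})$ for small real $x$. Integration in polar coordinates gives
\[
2\pi\int_\RR H(x)\,dx=\int_X\mu_s,
\]
which is finite and positive. Thus $H$ is integrable and non-zero. In view of \eqref{eq-density}, this contradicts Lemma~\ref{lem-ODE}.
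\end{proof}

\begin{remark}
The Hermitian matrix $(c_{jk})$ in Lemma~\ref{lem-periods} may be indefinite, and no positivity of Hodge bundles is used. This is why no K\"ahler assumption is required. For the same reason, the failure of nefness of the moduli divisor in relative dimension $2$, noted in \cite[\S4]{LS25}, causes no difficulty here.
\end{remark}

The main result now follows by a compactness argument.

\begin{proof}[Proof of Theorem~\ref{main-theorem}]
We may assume that $\mathcal V\neq0$. Let $G$ be the closure of $\rho_m(\Bim(X))$ in $\GL(\mathcal V)$. For $s,t\in\mathcal V$ with $s\neq0$, put $\nu_{s,t}=(t/s)_*\mu_s$. We claim that
\begin{equation}
\label{eq-invariance}
\nu_{\gamma s,\gamma t}=\nu_{s,t}\qquad\text{for all }\gamma\in G.
\end{equation}
For $\gamma\in\rho_m(\Bim(X))$ this is formula \eqref{eq-change}. To pass to the closure, it is enough to check that for every bounded continuous function $\varphi$ on $\CC$ the integral
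\[
\int_\CC\varphi\,d\nu_{s,t}=\int_X\varphi(t/s)\,\mu_s
\]
is continuous on $(\mathcal V\setminus\{0\})\times\mathcal V$. This follows from dominated convergence: if $(s_k,t_k)\to(s,t)$, then the integrands on the right are bounded by a fixed volume form and converge pointwise outside the zero set of $s$.

Comparing total masses in \eqref{eq-invariance}, we see that $G$ preserves the function
\[
\|s\|=\Big(\int_X\mu_s\Big)^{m/2}.
\]
This function is continuous and positive on $\mathcal V\setminus\{0\}$, and $\|cs\|=|c|\,\|s\|$. So it lies between two positive multiples of a norm. Hence the elements of $G$ and their inverses are uniformly bounded, and the closed subgroup $G\subset\GL(\mathcal V)$ is a compact Lie group.

Let $A$ be an element of the Lie algebra of $G$. Since $G$ preserves a Hermitian inner product, $A$ is diagonalizable with purely imaginary eigenvalues. Suppose that it has eigenvectors $s$ and $t$ with distinct eigenvalues $i\lambda_1$ and $i\lambda_2$. Then the function $t/s$ is non-constant. Applying \eqref{eq-invariance} to $\gamma=\exp(\tau A)$, we get
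\[
\nu_{s,t}=\nu_{e^{i\lambda_1\tau}s,\;e^{i\lambda_2\tau}t}
=\big(e^{i(\lambda_2-\lambda_1)\tau}\,t/s\big)_*\mu_s
\qquad\text{for all }\tau\in\RR.
\]
Thus $\nu_{s,t}$ is invariant under all rotations, contrary to Proposition~\ref{prop-not-invariant}.

We conclude that every $A$ is scalar, so the identity component of $G$ consists of scalar operators. This component has finite index in the compact Lie group $G$. Therefore the image of $G$ in $\PGL(\mathcal V)$ is finite, and so is its subgroup $\overline\rho_m(\Bim(X))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-LS}]
This is the case $\kappa(X)=\dim X-1$ of Theorem~\ref{main-theorem}.
\end{proof}

\end{document}
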